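\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\TE}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\dd}{\mathsf d}
\newcommand{\tg}{\mathbf t}
\newcommand{\pv}{\operatorname{pv}\!}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Large Lipschitz data for the Peskin problem]{Existence and non-uniqueness for the fully nonlinear Peskin problem with large Lipschitz data}
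\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a closed elastic string with a general tension law in a planar Stokes fluid. For every bi-Lipschitz parametrization of a $C^1$ curve we construct a solution that is classical for positive times. The initial stretching may have jumps of any size. For a class of laws that includes Hooke's law, the curve may also have corners of any exterior angle less than $\pi/4$. Under a condition on the shape of the string, the solution is global and converges to a circle. We then show that uniqueness fails at this regularity. There is a smooth increasing tension law for which a circle with one jump in its stretching gives rise to a continuum of solutions. Thus the known critical well-posedness theory does not extend to all bi-Lipschitz data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

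The Peskin problem is the basic model behind the immersed boundary method \cite{Pes}. A closed string $X(t,\theta)$, with material coordinate $\theta\in\T=\R/2\pi\mathbb Z$, drives a Stokes flow in $\R^2$ and is carried by it:
\[
-\Delta u+\nabla p=\int_\T\partial_\theta\Big(\TE(|X'|)\frac{X'}{|X'|}\Big)\delta(x-X)\,d\theta,\qquad \nabla\cdot u=0,\qquad \partial_tX=u(t,X).
\]
Here $X'=\partial_\theta X$. Throughout the paper the tension law satisfies
\begin{equation}\label{H}
\TE\in C^{1,1}_{loc}(0,\infty),\qquad \TE>0,\qquad \TE'>0 .
\end{equation}
Identify $\R^2$ with $\C$ and put
\[
r=|X'|,\qquad \tg=X'/r,\qquad \sigma=\TE(r),\qquad d\ell=r\,d\theta,\qquad d\mu=\frac{\sigma\,d\ell}{4\pi}.
\]
The boundary integral formulation of \cite{CS} then reads
\begin{equation}\label{peskin}
\partial_tX(\theta)=\pv\int_\T\Re\Big[\frac{\tg(\eta)^2}{(X(\eta)-X(\theta))^2}\Big]\big(X(\eta)-X(\theta)\big)\,d\mu(\eta).
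\end{equation}

For Hooke's law $\TE(r)=r$, well-posedness was proved in subcritical spaces by Lin and Tong \cite{LT} and by Mori, Rodenberg and Spirn \cite{MRS}, and in critical spaces in \cite{GMS,CN}. For general laws, Rodenberg \cite{Rod} treated little H\"older spaces. Cameron and Strain \cite{CS} proved local well-posedness and optimal smoothing under \eqref{H} for $X_0'\in\dot B^{1/2}_{2,1}$, a critical space of continuous functions. Garc\'ia-Ju\'arez and Haziot \cite{GH} obtained global solutions near a circle, allowing small corners. To our knowledge the most general local results are those of Chen, Hu and Nguyen \cite{CHN1,CHN2}, for smooth $\TE$. They require $X_0'$ to be bounded and close to a smooth function, either in $L^\infty$ or in $\dot B^0_{\infty,\infty}$. In all these results any jump of $X_0'$ must be small.

Non-perturbative results are known for Hooke's law. Tong \cite{Tong} solved the problem of a straight string with data of finite energy, and proved uniqueness when $\log r$ is initially in $L^\infty\cap H^{1/2}$. Tong and Wei \cite{TW} transferred the existence result to exactly circular strings. They also discovered maximum principles for the curvature and for the angle
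\begin{equation}\label{Phi}
\Phi(\theta,\eta)=\arg\frac{X'(\theta)X'(\eta)}{(X(\theta)-X(\eta))^2},
\end{equation}
valid when $|\Phi|<\pi/4$ on all of $\T^2$. They observed that these principles hold for any tension. For Hooke's law and little H\"older data they deduced global existence.

\subsection{Scaling}
The equation is invariant under $X\mapsto\lambda^{-1}X(\lambda t,\lambda\theta)$. So are $\|X'\|_{L^\infty}$ and the arc-chord number
\[
|X|_*=\inf_{\theta\ne\eta}\frac{|X(\theta)-X(\eta)|}{|\theta-\eta|},
\]
where $|\theta-\eta|$ is the distance on $\T$. We call $X$ \emph{bi-Lipschitz} if $X'\in L^\infty$ and $|X|_*>0$. This is the natural critical class in which the problem is uniformly parabolic for every law \eqref{H}. One would like local well-posedness in the whole class. We prove existence with no restriction on the stretching, and we show that well-posedness in the whole class is false.

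\subsection{Notation}
We write $\dd(\theta,\eta)=|X(\theta)-X(\eta)|$. The curvature is $\kappa$, and $K=\|\kappa\|_{L^\infty}$. The $C^\gamma$ seminorm in $\theta$ is $[\,\cdot\,]_\gamma$, and $\jb{x}=(1+x^2)^{1/2}$. The Hilbert transform on $\R$ or $\T$ is $H$, normalized so that $\Lambda=H\partial_x=(-\Delta)^{1/2}$.

For a bi-Lipschitz $X_0$, formula \eqref{Phi} defines $\Phi_0\in(-\pi,\pi]$ almost everywhere. We set
\[
\omega(X_0)=\lim_{\delta\to0}\ \esssup_{|\theta-\eta|<\delta}|\Phi_0(\theta,\eta)| .
\]
Both $\omega(X_0)$ and $\|\Phi_0\|_{L^\infty}$ depend only on the curve $X_0(\T)$, not on its parametrization. For a $C^1$ curve $\omega=0$. For a piecewise $C^1$ curve, $\omega$ is the largest exterior angle. For a circle $\Phi_0=0$.

\subsection{Main results}

\begin{definition}\label{def}
A \emph{solution} on $[0,T]$ with data $X_0$ is a map $X\in C([0,T]\times\T)\cap C^2((0,T]\times\T)$ that satisfies \eqref{peskin} pointwise for $t>0$, with $X(0)=X_0$ and
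\[
\sup_{0\le t\le T}\big(\|X'(t)\|_{L^\infty}+|X(t)|_*^{-1}\big)<\infty,\qquad \lim_{t\to0}\|X'(t)-X_0'\|_{L^2}=0 .
\]
\end{definition}

This is the notion of strong solution in \cite{CS}, except that $X_0'$ is attained in $L^2$. Uniform convergence is impossible when $X_0'$ is discontinuous.

\begin{theorem}[Existence and smoothing]\label{thm:local}
Assume \eqref{H} and let $X_0$ be bi-Lipschitz. There is $\omega_*\in(0,\pi/4]$, depending only on $\TE$, $\|X_0'\|_{L^\infty}$ and $|X_0|_*$, such that if $\omega(X_0)<\omega_*$, then a solution exists on some interval $[0,T]$. For all $0<\gamma<1$ it belongs to $C^{2,\gamma}_{loc}((0,T]\times\T)$ and satisfies
\begin{equation}\label{rates}
\sup_{0<t\le T}\big(tK(t)+t^\gamma[X'(t)]_\gamma\big)<\infty .
\end{equation}
If $\TE\in C^{k,\gamma}_{loc}$ with $k\ge2$, then $X\in C^{k+1,\gamma}_{loc}((0,T]\times\T)$.

One can take $\omega_*=\pi/4$ if there are $c,C,p>0$ such that
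\begin{equation}\label{P}
c\,r\le\TE(r)\le Cr^p\qquad(0<r\le1).
\end{equation}
\end{theorem}

\begin{theorem}[Global existence]\label{thm:global}
In Theorem \ref{thm:local}, assume also that $\|\Phi_0\|_{L^\infty}<\pi/4$. Then the solution can be taken global, and it converges exponentially in $C^2(\T)$ to a uniformly parametrized circle. In particular this holds for the unique solution of \cite{CS}, for every law \eqref{H}, whenever $X_0'\in\dot B^{1/2}_{2,1}$, $|X_0|_*>0$ and $\|\Phi_0\|_{L^\infty}<\pi/4$.
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
There exist a law $\TE\in C^\infty([0,\infty))$ with $\TE'>0$, linear near $0$ and near $\infty$, and a bi-Lipschitz parametrization $X_0$ of the unit circle, smooth except for one jump of $|X_0'|$, with the following property. There is a continuum of distinct global solutions with data $X_0$. All of them are $C^\infty$ for $t>0$ and satisfy \eqref{rates}.
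\end{theorem}

\subsection{Discussion of the assumptions}
Theorem \ref{thm:local} applies to every law \eqref{H} and every $C^1$ curve, with $|X_0'|$ an arbitrary measurable function bounded above and below. Condition \eqref{P} holds for $r^p$ with $0<p\le1$, for $\arctan r$, and for all laws in the quantitative theorems of \cite{CS}. For these laws the theorem covers, for example, every bi-Lipschitz parametrization of a regular polygon with at least nine sides.

The data in Theorem \ref{thm:nonunique} satisfy the hypotheses of Theorems \ref{thm:local} and \ref{thm:global}, so uniqueness cannot be added to either. Likewise the smallness of the jumps in \cite{GH,CHN1,CHN2} cannot be dropped.

The law in Theorem \ref{thm:nonunique} is specially constructed, and we do not decide uniqueness for Hooke's law with large jumps. We also do not prove existence when $\omega(X_0)\ge\omega_*$. In particular, the $\dot B^0_{\infty,\infty}$ class of \cite{CHN1} contains curves that are not covered here.

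\subsection{Results that we use}
The first is from \cite[\S1.3, \S1.4 and \S7]{CS}.

\begin{theorem}[Cameron and Strain]\label{thm:CS}
Assume \eqref{H}, $X_0'\in\dot B^{1/2}_{2,1}$ and $|X_0|_*>0$. Then \eqref{peskin} has a solution on some $[0,T]$ with $X'\in C([0,T]\times\T)$, unique among weak solutions. For $t>0$ it is $C^{2,\gamma}$ for all $\gamma<1$, and it is $C^{k+1,\gamma}$ if $\TE\in C^{k,\gamma}_{loc}$, $k\ge2$. If $\|X_0'\|_{C^{3/4}}+|X_0|_*^{-1}\le M$, then $T$ and the $C^{2,\gamma}$ bounds at positive times are controlled by $M$ and by the constants of \eqref{H} on a compact interval determined by $M$.
\end{theorem}

The second is David's theorem \cite{Dav}. A smooth odd kernel, homogeneous of degree $-1$, defines a singular integral on a chord-arc curve that is bounded on $L^2(d\ell)$, and hence from $L^\infty$ to $BMO(d\ell)$. The norms depend only on the kernel and the chord-arc constant.

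The third is the nonlocal De Giorgi--Nash--Moser theorem \cite{CCV}, \cite[Theorem 1.2]{FK}. Suppose that $\mathsf a$ is measurable, symmetric in $(\theta,\eta)$, and lies between two positive constants. Then a bounded solution of
\begin{equation}\label{DG}
\partial_tv=\pv\int_\R\mathsf a(t,\theta,\eta)\frac{v(\eta)-v(\theta)}{(\eta-\theta)^2}\,d\eta+f\qquad\text{on }(0,1]\times\R
\end{equation}
satisfies $\|v\|_{C^\alpha([1/2,1]\times\R)}\le C(\|v\|_{L^\infty}+\|f\|_{L^\infty})$, where $\alpha>0$ and $C$ depend only on these constants. The references have $f=0$; the general case follows by scaling and Duhamel's formula.

\subsection{Overview of the proof}
The existence proof starts from the geometric equations of Tong and Wei \cite{TW}. We localize their maximum principle for $\Phi$ to small scales. The main difficulty is then a lower bound for $r$, since curvature of size $1/t$ compresses the string at a rate that is not integrable in time. We balance this compression against the pull of the material at distance about $Nt$, which has not yet had time to contract. A $BMO$ bound on the velocity makes $N$ only logarithmic in the lower bound being proved, and this closes the estimate.

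For non-uniqueness we use an unstable forward self-similar solution. This strategy is due to Jia and \v Sver\'ak \cite{JS}. It was carried out with a force in \cite{Vis,ABC}, and for the semilinear heat equation in \cite{GHLL}. Here there is no force. Instead we choose the profile first and read off the tension law from it. We arrange that the velocity in similarity variables nearly has a double zero. The nearby complex zeros produce an eigenvalue, and the sign of its real part is decided by a third derivative that we can control.

\subsection{Outline}
In \S\ref{sec:geom} we derive the geometric equations. The main estimate is stated in \S\ref{sec:main} and is completed in \S\ref{sec:arc} and \S\ref{sec:reg}. The unstable profile is built in \S\ref{sec:profile}. The three theorems are proved in \S\ref{sec:proof}. Appendix \ref{sec:approx} contains the approximation of the data.

\section{Derivation of the geometric equations}\label{sec:geom}

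In \S\S\ref{sec:geom}--\ref{sec:reg}, $X$ is a smooth embedded solution, and $\Phi$ is the continuous real branch of \eqref{Phi} that vanishes on the diagonal. It is a symmetric function on $\T^2$. Put
\[
\tilde\kappa(\theta,\eta)=2\Im\frac{\tg(\theta)}{X(\theta)-X(\eta)} .
\]
For distinct $\theta_0,\theta_1,\theta_2$ we write $X_j$, $\tg_j$, $\dd_{ij}$, $\Phi_{ij}$ for the values at these points. Let $J_0$ be the arc between $\theta_1$ and $\theta_2$ that avoids $\theta_0$, and let
\begin{equation}\label{Z}
Z_0=\int_{J_0}\frac{e^{i\Phi(\theta_0,\cdot)}}{\dd(\theta_0,\cdot)^2}\,d\ell=\pm\frac{\tg_0\,(X_2-X_1)}{(X_1-X_0)(X_2-X_0)},\qquad\gamma_0=\arg Z_0\in(-\pi,\pi].
\end{equation}
The sign is that of the cyclic order of the points. Define $Z_j$ and $\gamma_j$ by permutation. Multiplying these formulas gives $\Phi_{ij}=\gamma_i+\gamma_j$ modulo $2\pi$.

The following identities are due to Tong and Wei \cite{TW}. We include a short derivation for general tension.

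\begin{lemma}\label{lem:identities}
We have
\begin{align}
\partial_t\log r(\theta)&=\frac1{4\pi}\pv\int_\T\frac{\sigma(\eta)\cos2\Phi-\sigma(\theta)\cos\Phi}{\dd^2}\,d\ell(\eta),\label{eq:r}\\
\partial_t\kappa(\theta)&=3\pv\int_\T\frac{\cos2\Phi}{\dd^2}\big(\tilde\kappa(\theta,\eta)-\kappa(\theta)\big)\,d\mu(\eta),\label{eq:kappa}\\
\partial_t\Phi_{12}&=-2\sum_{j=1}^2\pv\int_\T\frac{\cos(\gamma_0+\Phi_{0j})\sin\gamma_j}{\dd_{0j}^2}\,d\mu(\theta_0).\label{eq:Phi}
\end{align}
\end{lemma}

\begin{proof}
Near the diagonal, the integrand of \eqref{peskin} is a smooth function divided by $\eta-\theta$. We may therefore differentiate under the integral if we read it as a Hadamard finite part. For a simple pole this is the principal value. So it suffices to compute the rates of change, denoted by a dot, caused by one source point $\eta=\theta_0$.

Normalize $X(\eta)=0$ and $\tg(\eta)=1$. The velocity field of the source is $v(z)=-z\Re z^{-2}$. Write $X(\theta)=\dd e^{i\beta}$ and $\tg(\theta)=e^{i\alpha}$, so that $\Phi=\alpha-2\beta$. From $\dot X'/X'=\partial_zv+e^{-2i\alpha}\partial_{\bar z}v$ we get
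\[
\frac{\dot r}r=\frac{\cos2\Phi}{\dd^2},\qquad\dot\alpha=-\frac{\sin2\Phi+\sin2\beta}{\dd^2}.
\]
The finite part of $\int e^{i\Phi}\dd^{-2}d\ell(\eta)$ vanishes, because the integrand is a derivative in $\eta$. This gives \eqref{eq:r}.

Next, $\dot\kappa=\partial_\ell\dot\alpha-\kappa\dot r/r$. Use $\partial_\ell\dd=\cos(\alpha-\beta)$, $\partial_\ell\beta=\sin(\alpha-\beta)/\dd=\tilde\kappa/2$, and
\[
\cos(\alpha-\beta)(\sin2\Phi+\sin2\beta)=\sin(\alpha-\beta)(\cos2\Phi+\cos2\beta).
\]
The result is $\dot\kappa=3\dd^{-2}(\tilde\kappa-\kappa)\cos2\Phi$.

Finally, by \eqref{Z} we can write $1/X_j=e^{i\gamma_0}(a_j+ih)$ with $a_1,a_2,h$ real. Then
\begin{align*}
\Im\frac{v(X_1)-v(X_2)}{X_1-X_2}&=h(a_1+a_2)\cos2\gamma_0-2h^2\sin2\gamma_0,\\
-\dd_{0j}^{-2}\sin2\beta_j&=(a_j^2-h^2)\sin2\gamma_0+2a_jh\cos2\gamma_0 .
\end{align*}
Hence $\dot\Phi_{12}=\sum_j\dd_{0j}^{-2}(\sin2\gamma_0-\sin2\Phi_{0j})$, which is \eqref{eq:Phi}.
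\end{proof}

Let $\omega<\pi/4$ and $D>0$. We say that $X$ satisfies $G(\omega,D)$ if for every $\theta$ there are $\eta_-<\theta<\eta_+\le\eta_-+2\pi$ such that
\[
|\Phi(\theta,\cdot)|\le\omega\ \text{ on }[\eta_-,\eta_+],\qquad\dd(\theta,\cdot)\ge D\ \text{ on }[\eta_+,\eta_-+2\pi].
\]

\begin{lemma}\label{lem:geom}
Assume $G(\omega,D)$. Put $D_1=D\sin(\frac\pi4-\omega)$ and $c_\omega=\cos(\frac\pi4+\omega)$. Then $\{\dd(\theta,\cdot)\le D_1\}$ is an arc around $\theta$, and on it $\dd$ increases away from $\theta$ at rate at least $c_\omega$ in arclength. Moreover $|\tilde\kappa|\le\max\{K,2/D_1\}$ everywhere, and
\begin{equation}\label{W}
\int_{\dd\le D_1}\frac{\cos\Phi-\cos2\Phi}{\dd^2}\,d\ell\le Cc_\omega^{-2}\,\omega K .
\end{equation}
\end{lemma}

\begin{proof}
For $\theta<\eta\le\eta_+$ let $w(\eta)=\tg(\theta)/(X(\eta)-X(\theta))$. Then
\[
w(\eta)=w(\eta_+)+\int_\eta^{\eta_+}e^{i\Phi}\dd^{-2}\,d\ell ,
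\]
so $w$ is within $1/D$ of the sector $|\arg z|\le\omega$. Since $|w|=1/\dd$,
\begin{equation}\label{chord}
|\arg w|\le\omega+\arcsin(\dd/D)\qquad\text{when }\dd<D .
\end{equation}
Thus $\partial_\ell\dd=\cos(\Phi-\arg w)\ge c_\omega$ wherever $\dd\le D_1$. The same holds on the other side of $\theta$. This proves the first claim.

For fixed $\eta$ we have $\partial_\theta(\tilde\kappa\dd^2)=\kappa\,\partial_\theta(\dd^2)$. If $\dd\le D_1$, then $\dd$ is monotone between $\eta$ and $\theta$, so $\tilde\kappa$ is an average of $\kappa$. Otherwise $|\tilde\kappa|\le2/\dd\le2/D_1$.

For \eqref{W}, use $\cos\Phi-\cos2\Phi\le\frac32\Phi^2$ and $|\Phi|\le\min\{\omega,2K\ell\}$, where $\ell$ is the arclength from $\theta$.
\end{proof}

\section{Main estimate}\label{sec:main}

Let $\psi(s)=2-2\cos s$, and write $\psi$ for $\psi(\theta-\eta)$.

\begin{proposition}\label{prop:main}
Given $\TE$ and $0<\rho\le b$, there is $\omega_*\in(0,\pi/4]$, equal to $\pi/4$ under \eqref{P}, with the following property. Let $X$ be a smooth solution on $[0,t_1]$ such that
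\[
r(0)\le b,\qquad|X(0)|_*\ge\rho,\qquad|\Phi(0)|\le\omega_0+A\psi,
\]
where $\omega_0<\omega_*$ and $A\ge0$. Then for $0<t\le\min\{t_1,T_*\}$ and $0<\gamma<1$,
\[
\|X'\|_{L^\infty}+|X|_*^{-1}+tK+t^\gamma[X']_\gamma+t^{-2/3}\|X-X(0)\|_{L^\infty}\le C_\gamma .
\]
Here $T_*>0$ depends only on $\TE,\rho,b,\omega_0,A$, and $C_\gamma$ depends on these and on $\gamma$.
\end{proposition}

Fix $\omega_0<\omega_1<\omega_2<\omega_*$ and $\delta\in(0,1]$ with $A\delta^2\le\omega_2-\omega_1$. Put $D=\rho\delta/2$ and $D_1=D\sin(\frac\pi4-\omega_2)$. We use a continuity argument, with the assumptions
\begin{equation}\label{boot}
a\le r\le2b,\qquad\|X-X(0)\|_{L^\infty}\le\frac{D_1}2,\qquad B(t):=\max_{\T^2}(|\Phi|-A\psi)\le\omega_1 .
\end{equation}
The numbers $a\le\rho/8$ and $\omega_*$ are chosen in \S\ref{sec:arc}.

In this section and the next, $c$ and $C$ depend only on $\TE,\rho,b$ and a lower bound for $\frac\pi4-\omega_2$. They do not depend on $a$ or $A$. The constant $C_*$ and the small time $T_*\le1$ may depend on all the parameters.

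Under \eqref{boot} we have $\dd\ge\rho|\theta-\eta|-D_1$, so $G(\omega_2,D)$ holds. If $\dd\ge D_1$, then also $\dd\ge\rho|\theta-\eta|/2$. Together with Lemma \ref{lem:geom} this shows that
\begin{equation}\label{chordarc}
X(t,\T)\text{ has chord-arc constant at most }C,\qquad|X(t)|_*\ge ca .
\end{equation}
The next lemma is the localized maximum principle for the angle.

\begin{lemma}\label{lem:angle}
Assume \eqref{boot} and $[X'(t)]_{1/2}\le C_*t^{-1/2}$ for $0<t\le T_*$. Then $B(t)\le\omega_0+C_*t^{1/2}$.
\end{lemma}

\begin{proof}
It suffices to show that $\partial_t\Phi_{12}\le C_*t^{-1/2}$ at any pair with $\Phi_{12}-A\psi=B>0$. The other sign follows by conjugating $X$. Let $h=|\theta_1-\theta_2|>0$. By symmetry we only treat the term $j=1$ in \eqref{eq:Phi}. Implied constants in this proof are of type $C_*$.

The distance from $e^{i\Phi}$ to the convex sector $|\arg z|\le B$ is at most $A\psi\le C_*\dd^2$. Hence, for any triple, $Z_0$ is within $C_*|J_0|$ of this sector. If $|J_0|\le\pi$, then $|J_0|\le C_*\dd_{12}$. If $|J_0|>\pi$, then $\max\{\dd_{01},\dd_{02}\}\le C_*\dd_{12}$. Since $|Z_0|=\dd_{12}/(\dd_{01}\dd_{02})$, in both cases
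\begin{equation}\label{gamma}
|\gamma_0|\le B+C_*\min\{\dd_{01},\dd_{02}\}.
\end{equation}
The same holds after permuting the indices.

Let $s=\theta_0-\theta_1\in[-\pi,\pi]$, and let $s_0>0$ be a small constant. The range $|s|>s_0$ contributes $O(1)$. For $|s|\le s_0$ we have $|\gamma_0|,|\Phi_{01}|<\pi/4$. Thus $\cos(\gamma_0+\Phi_{01})>0$ and $|\gamma_1|<\pi/2$, and we need an upper bound for $-\sin\gamma_1$.

If $h/2\le|s|\le s_0$, then \eqref{gamma} and $\Phi_{12}\ge B$ give $-\gamma_1=\gamma_2-\Phi_{12}\le C_*h$. This range contributes at most $C_*$.

If $|s|\le\min\{h/2,s_0\}$, then $J_2$ is the interval between $\theta_1$ and $\theta_0$, and
\[
-\sin\gamma_1=\sin(\gamma_2-\Phi_{12})=\int_{J_2}\sin\big(\Phi(\eta,\theta_2)-\Phi_{12}\big)\frac{r(\eta)\,d\eta}{|Z_2|\,\dd(\eta,\theta_2)^2}.
\]
By continuity $\Phi_{02}-\Phi_{12}=\gamma_0-\gamma_1$ in this range, so the argument of the sine is larger than $-3\pi/4$. By maximality it is at most
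\[
A\psi(\eta-\theta_2)-A\psi(\theta_1-\theta_2)=p(\eta-\theta_1)+O(s^2),\qquad p=A\psi'(\theta_1-\theta_2)=O(h).
\]
Hence the sine is at most $p(\eta-\theta_1)+O(s^2)$.

Let $\varepsilon=(|s|/t)^{1/2}+|s|/h$. The H\"older bound gives $|\gamma_0|+|\Phi_{01}|=O(\varepsilon)$, and
\[
\frac{r(\eta)}{|Z_2|\,\dd(\eta,\theta_2)^2}=\frac{1+O(\varepsilon)}{|s|},\qquad
\frac{\cos(\gamma_0+\Phi_{01})\,(\sigma r)(\theta_0)}{\dd_{01}^2}=\frac{\sigma(\theta_1)}{r(\theta_1)}\,\frac{1+O(\varepsilon)}{s^2}.
\]
Therefore $-\sin\gamma_1\le ps/2+O(h|s|\varepsilon)$. The odd term has principal value zero. What remains is at most $C_*\int_{|s|\le h/2}h\varepsilon|s|^{-1}ds\le C_*t^{-1/2}$.
\end{proof}

\section{Control of the arc-chord condition}\label{sec:arc}

\begin{lemma}\label{lem:arc}
One can choose $\omega_*$ as in Proposition \ref{prop:main}, and then $a$ and $T_*$, so that \eqref{boot} on $[0,t]\subset[0,T_*]$ implies
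\[
a<r<2b,\qquad\|X-X(0)\|_{L^\infty}\le C_*t^{2/3},\qquad tK\le C_* .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the upper bound.} At a maximum of $r$, the integrand in \eqref{eq:r} is nonpositive where $\dd\le D_1$. Hence $r\le be^{C_*t}<2b$.

\emph{Step 2: displacement.} The right side of \eqref{peskin} is a sum of two singular integrals. Their kernels are $1/z$ and $z/\bar z^2$, and their densities are constant multiples of $\sigma\tg^2$ and $\sigma\bar\tg^2$. By \eqref{chordarc} and David's theorem,
\[
\|\partial_tX\|_{L^2(d\ell)}+\|\partial_tX\|_{BMO(d\ell)}\le C .
\]
Thus $\|X-X(0)\|_{L^2(d\theta)}\le C_*t$. Interpolation with the Lipschitz bound gives the estimate in $L^\infty$.

Let $I$ be an interval with $|I|\le\pi$. Let $I_\pm$ be its two end subintervals of length $\rho|I|/(8b)$, and let $X_\pm$ be the $d\theta$-averages of $X$ over them. At $t=0$ we have $|X_+-X_-|\ge\frac34\rho|I|$. The normalized measure $d\theta$ on $I_\pm$ has density at most $Cb/a$ with respect to normalized arclength on $I$. By the John--Nirenberg inequality, $|\partial_t(X_+-X_-)|\le C\log(b/a)$. Consequently
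\begin{equation}\label{length}
\ell(I)\ge\tfrac12\rho|I|\qquad\text{if }|I|=Nt,\qquad\text{where }N=C\log(b/a).
\end{equation}
We take $T_*$ so small that $2bNT_*\le D_1$.

\emph{Step 3: curvature.} Suppose $K\ge8/D_1$, and take $\theta$ with $|\kappa(\theta)|=K$. By Lemma \ref{lem:geom}, $|\tilde\kappa|\le\min\{K,2/\dd\}$. So \eqref{eq:kappa} gives
\begin{equation}\label{Kdot}
\partial_t|\kappa(\theta)|\le-cK\int_{4/K\le\dd\le D_1}\frac{\sigma\,d\ell}{\dd^2}+C_*K .
\end{equation}

For a general law we take $a=\rho/8$ and require $\omega_*\le\pi/8$. Then $N\le C$, and the integral is at least $\TE(\rho/8)K/8$. Thus $\dot K\le-cK^2+C_*K$, and for small $T_*$,
\begin{equation}\label{K1}
NtK\le C .
\end{equation}

Under \eqref{P} we leave $a$ free and use $\sigma\ge cr$. Let $I=[\theta,\theta+Nt]$. By \eqref{length} and Lemma \ref{lem:geom}, $\dd(\theta,\theta+Nt)\ge4c_1Nt$ with $c_1=c_{\omega_2}\rho/8$. Put $y=\log(c_1NtK)$. When $y\ge0$, the Cauchy--Schwarz inequality gives
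\[
\int_{I\cap\{\dd\ge4/K\}}\frac{r^2\,d\eta}{\dd^2}\ge\frac1{Nt}\Big(\int_{I\cap\{\dd\ge4/K\}}\frac{d\ell}\dd\Big)^2\ge\frac{y^2}{Nt}.
\]
For small $T_*$, \eqref{Kdot} then gives $t\dot y\le2-cy^2/N$ whenever $y\ge0$. Since $y\to-\infty$ as $t\to0$, we get $y\le C\sqrt N$, that is,
\begin{equation}\label{K2}
NtK\le C\exp\big(C\sqrt{\log(b/a)}\big).
\end{equation}

\emph{Step 4: the lower bound.} Suppose that $r$ first reaches the value $a$ at $(t,\theta)$. Let $I=[\theta,\theta+Nt]$. By \eqref{length}, the part of $I$ where $r\ge\rho/4$ has arclength at least $\rho Nt/4$. On this part $\sigma(\eta)-\sigma(\theta)\ge\TE(\rho/4)-\TE(\rho/8)$ and $\dd\le2bNt$. Write the numerator in \eqref{eq:r} as
\[
(\sigma(\eta)-\sigma(\theta))\cos2\Phi-\sigma(\theta)(\cos\Phi-\cos2\Phi).
\]
With \eqref{W} we obtain
\[
\partial_t\log r(\theta)\ge\frac{c-C\,\TE(a)\,\omega_2\,NtK}{Nt}-C_* .
\]
For a general law, \eqref{K1} shows that the numerator is at least $c/2$ if $\omega_*$ is small in terms of $\TE,\rho,b$. Under \eqref{P} the same holds for any $\omega_2<\pi/4$ once $a$ is small. Indeed we have \eqref{K2}, and $a^p\exp(C\sqrt{\log(b/a)})\to0$ as $a\to0$. For small $T_*$ it follows that $\partial_tr(\theta)>0$, a contradiction.
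\end{proof}

\section{Higher regularity}\label{sec:reg}

\begin{lemma}\label{lem:holder}
Let $0<h\le1$. Suppose that on $[t_0-h,t_0]$ we have $G(\omega,D)$ and $\|X'\|_{L^\infty}+|X|_*^{-1}+hK\le M$. Then $[X'(t_0)]_\gamma\le Ch^{-\gamma}$ for every $0<\gamma<1$, where $C=C(\TE,\omega,D,M,\gamma)$.
\end{lemma}

\begin{proof}
The function $\tg$ is Lipschitz in $\theta$ with constant $C/h$, so we need only estimate $r$. Regard $r$ as a periodic function on $\R$. For $|\theta-\eta|\le\min\{1,D_1/M\}$ put
\[
\mathsf a=\frac{r(\theta)r(\eta)(\theta-\eta)^2\cos2\Phi}{4\pi\dd^2}\int_0^1\TE'\big(sr(\eta)+(1-s)r(\theta)\big)\,ds,
\]
and put $\mathsf a=1$ elsewhere. By \eqref{eq:r} and \eqref{W}, $r$ solves \eqref{DG} with $|f|\le C/h$. Rescale both variables so that the time interval is $[0,1]$. Then $r$ is uniformly H\"older continuous on $[\frac12,1]\times\R$. Consequently $\mathsf a(t,\theta,\eta)\to\TE'(r(\bar t,\bar\theta))/4\pi$ as $(t,\theta,\eta)\to(\bar t,\bar\theta,\bar\theta)$, with a uniform modulus.

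We claim that $N=\sup_{1/2\le t\le1}(t-\frac12)^\gamma[r(t)]_\gamma$ is bounded. Otherwise there are solutions $r_n$ with $N_n\to\infty$, and $t_n,\theta_n$ and $h_n>0$ such that
\[
o_n:=|r_n(t_n,\theta_n+h_n)-r_n(t_n,\theta_n)|\ge\tfrac12N_nh_n^\gamma(t_n-\tfrac12)^{-\gamma}.
\]
Then $h_n/(t_n-\frac12)\to0$ and $h_n/o_n\to0$. The functions
\[
v_n(s,y)=o_n^{-1}\big(r_n(t_n+h_ns,\theta_n+h_ny)-r_n(t_n,\theta_n)\big)
\]
satisfy $[v_n(s)]_\gamma\le4$ on intervals that exhaust $s\le0$. The symmetric weak form of \eqref{DG} converges absolutely for such functions, and it bounds $\partial_s\int v_n\varphi$ for each test function $\varphi$.

A subsequence therefore converges locally uniformly to a solution of $\partial_sv+c\Lambda v=0$ on $s\le0$, with a constant $c>0$, $[v(s)]_\gamma\le4$ and $|v(0,1)-v(0,0)|=1$. The function $v(s,y+1)-v(s,y)$ is a bounded ancient solution, so it is constant. The constant is zero because $v$ grows sublinearly. This is a contradiction.
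\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The inequalities \eqref{boot} are strict at $t=0$. While they hold, Lemma \ref{lem:arc} and \eqref{chordarc} allow us to apply Lemma \ref{lem:holder} on $[t/2,t]$. Then Lemma \ref{lem:angle} applies as well. For small $T_*$ these lemmas show that \eqref{boot} remains strict, and they give the stated bounds.
\end{proof}

\section{An unstable self-similar profile}\label{sec:profile}

In this section and in \S\ref{sec:nonunique}, the letters used for constants above are reassigned. As we recall in \S\ref{sec:nonunique}, circular strings are governed by
\begin{equation}\label{scalar}
\partial_tq+(Hq)\,\partial_xq+g(q)\Lambda q=0,
\end{equation}
where the positive function $g$ encodes the tension law. For constant $g$ this is the equation of \cite{CCF} with critical dissipation.

On $\R$, a profile $Q$ with $m=Q'$ gives a self-similar solution in a moving frame if
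\begin{equation}\label{profile}
bm+g(Q)V'=0,\qquad V'=Hm,\qquad b=V-x .
\end{equation}
The linearization in similarity variables is
\[
\LL w=-bw'-g(Q)\Lambda w-mHw-g'(Q)V'w .
\]

\begin{proposition}\label{prop:unstable}
There is a smooth solution of \eqref{profile} with the following properties.
\begin{enumerate}
\item We have $m>0$, and $|\partial^jm|\le C_j\jb x^{-2}$ and $|\partial^jV'|\le C_j\jb x^{-1}$ for all $j\ge0$.
\item The function $g\in C^\infty(\R)$ is positive. It equals one constant outside a compact subset of $(q_-,q_+)$, where $q_\pm=Q(\pm\infty)$.
\item There are $0\ne w\in L^2(\R)$ and $\lambda$ with $\Re\lambda>0$ such that $\LL w=\lambda w$.
\end{enumerate}
\end{proposition}

We shall construct $m$ and $V$ so that $k=-V'/b$ is smooth and positive. Then $g$ is defined by $g(Q)=m/k$.

\subsection{Reformulation of the eigenvalue problem}
For $\Im z>0$ let
\[
\frac1{\Omega(z)}=\frac1\pi\int\frac{m(y)}{z-y}\,dy .
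\]
Then $\Im\Omega\ge0$, and $1/\Omega=V'-im$ on $\R$. In all cases below, $\Omega$ has continuous boundary values $A+iB$ with $B$ bounded. It therefore has the Herglotz representation
\[
\Omega(z)=az+c+\mathcal CB(z),\qquad\mathcal Cf(z)=\frac1\pi\int f(y)\Big(\frac1{y-z}-\frac y{1+y^2}\Big)dy,
\]
with $a=\pi/\int m$ and $c=\Re\Omega(i)$.

For $\zeta\in L^{3/2}(\R)$ put $\xi(x)=\int_0^x\zeta$, so that $[\xi]_{1/3}\le\|\zeta\|_{L^{3/2}}$. Define
\begin{align*}
\DD\xi&=\Omega\xi-\mathcal C(B\xi)\\
&=(ax+c)\xi+\frac1\pi\int B(y)\big(\xi(x)-\xi(y)\big)\Big(\frac1{y-x}-\frac y{1+y^2}\Big)dy .
\end{align*}
The last integral is bounded by $C\|B\|_{L^\infty}\|\zeta\|_{L^{3/2}}\jb x^{1/2}$. Finally let
\[
\FF(\lambda)(\zeta,c_1,c_2)=\zeta-k\big[(\lambda+1)\DD\xi-\xi+c_1+c_2x\big].
\]

\begin{lemma}\label{lem:fredholm}
Let $k\in L^{3/2}_{loc}$ be any function such that $ax^2k$ is bounded on $|x|\ge10$ and tends to $1$ at $\pm\infty$. For $\Re\lambda>-2/3$, the operator $\FF(\lambda):L^{3/2}\times\C^2\to L^{3/2}$ is Fredholm of index zero. It depends continuously in norm on
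\begin{equation}\label{topology}
a,\ c,\qquad B\in L^\infty,\qquad k\in L^{3/2}(-10,10),\qquad x^2k\in L^\infty(|x|\ge10).
\end{equation}
\end{lemma}

\begin{proof}
Boundedness and continuity follow from the bound above and Hardy's inequality. The same bounds and dominated convergence show that $\FF(\lambda)$ differs by a compact operator from
\[
(\zeta,c_1,c_2)\mapsto\zeta-(\lambda+1)\mathbf 1_{|x|>10}\,\xi/x .
\]
On $x>10$, the equation $\xi'-(\lambda+1)\xi/x=f$ has exactly one solution with $\xi'\in L^{3/2}$, namely $\xi=-x\int_1^\infty s^{-\lambda-1}f(xs)\,ds$. The same holds on $x<-10$. Matching at $\pm10$ imposes two independent conditions on $f$. So the model operator has a kernel and a cokernel of dimension two.
\end{proof}

\begin{lemma}\label{lem:eigen}
Suppose that \eqref{profile} and properties (1) and (2) hold, and let $k=m/g(Q)$. If $\Re\lambda>0$ and $\FF(\lambda)$ is not injective, then $\lambda$ is an $L^2$ eigenvalue of $\LL$.
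\end{lemma}

\begin{proof}
Let $\mathcal M\varphi=V'\varphi-H(m\varphi)$. Then $\mathcal M1=0$, and $\mathcal Mx$ is constant. For real $\xi$, the function $F=\mathcal C(B\xi)/\Omega$ is $O(\jb z^{-2/3}\log(2+|z|))$, so it lies in the Hardy space $H^2$ and $\Re F=-H\Im F$. On $\R$ we have $(V'-im)\DD\xi=\xi-F$, with $\DD\xi$ real. Hence $\mathcal M\DD\xi=\xi$, and by linearity this holds for complex $\xi$.

A nonzero element of the kernel has nonconstant $\xi$. Put $\varphi=(\lambda+1)\DD\xi+c_1+c_2x$. After adding one constant to both $\xi$ and $\varphi$, we have
\[
k\varphi=\xi'+k\xi,\qquad\mathcal M\varphi=(\lambda+1)\xi .
\]
So $w=m\varphi$ is nonzero, and it is $O(\jb x^{-2/3})$. Let $u=w/g(Q)=k\varphi$. Then $Hw=-bu-(\lambda+1)\xi$. Using \eqref{profile}, $kb=-V'$ and $b'=V'-1$, we find
\[
\frac{\LL w}{g(Q)}=-bu'-(Hw)'-kHw=(b'+kb)u+(\lambda+1)(\xi'+k\xi)=\lambda u .\qedhere
\]
\end{proof}

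\subsection{A singular profile}
The function $x/\operatorname{arccosh}x$ on $(1,\infty)$ has a unique minimum point $\hat x$. It is nondegenerate, and $3/2<\hat x<2$. Fix $0\le\chi_0\in C_c^\infty(2,3)$, not identically zero. For small $\eta>0$ and a parameter $M>0$, put
\[
\phi(x)=\eta^{3/2}\chi_0\Big(\frac{x-\hat x}\eta\Big),\qquad E(z)=\exp\Big(\frac1\pi\int\frac{\phi(y)}{y-z}\,dy\Big),\qquad\Omega(z)=\frac{\sqrt{z^2-1}}M\,E(z).
\]
On $\R$, the argument of $\Omega$ is $\pi$ for $x<-1$, $\pi/2$ for $|x|<1$, and $\phi$ for $x>1$. Thus $V'=\Re(1/\Omega)$ is negative, zero and positive on these three sets. The function $B$ is supported in $[-1,1]\cup I$, where $I=[\hat x+2\eta,\hat x+3\eta]$, and $B=O(\eta^{3/2})$ on $I$.

Let $x_0=O(\eta^{5/2})$ be the unique zero of $\partial_x\log|\Omega|$ in $(-1,1)$. Normalize $V=x_0$ on $[-1,1]$, and put $k=0$ there. Then $b>0$ for $x\le-1$. For $x\ge1$,
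\[
b=x_0-x+MU(x),\qquad U(x)=\int_1^x\frac{\Re(1/E(y))}{\sqrt{y^2-1}}\,dy .
\]
We have $E-1=O(\eta^{3/2})$ and $E'=O(\eta^{1/2}\jb x^{-2})$, so $U$ is strictly concave. The minimum $M_*$ of $(x-x_0)/U(x)$ is attained at a single point $x_*=\hat x+O(\eta^{3/2})$.

If $M<M_*$, then $b<0$ on $[1,\infty)$, and $k\ge0$ satisfies the hypotheses of Lemma \ref{lem:fredholm}. If $M=M_*$, then $-b$ is comparable to $(x-x_*)^2/x$ on $[1,\infty)$, uniformly in $\eta$. Moreover $(\log E)''(x_*)=\frac2\pi\int\phi(y)(y-x_*)^{-3}dy$ is positive and of order $\eta^{-1/2}$. Hence, for small $\eta$,
\begin{equation}\label{ghost}
b(x_*)=b'(x_*)=0,\qquad b''(x_*)<0,\qquad b'''(x_*)<0\qquad\text{when }M=M_* .
\end{equation}

\begin{lemma}\label{lem:singular}
Let $\eta$ be small, and then let $M<M_*$ be close to $M_*$. There is $\lambda_0$ with $\Re\lambda_0>0$ such that $\FF(\lambda)$ is invertible in a punctured neighborhood of $\lambda_0$, but not at $\lambda_0$.
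\end{lemma}

\begin{proof}
Since $B$ has compact support,
\[
P:=(\lambda+1)(\DD\xi-A\xi)+c_1+c_2x=(\lambda+1)H(B\xi)+\tilde c_1+c_2x
\]
for a constant $\tilde c_1$. For $|x|>1$ we have $V'A=\cos^2\phi$. The equation $\FF(\lambda)(\zeta,c_1,c_2)=0$ therefore says that $\xi=0$ on $[-1,1]$ and
\begin{equation}\label{ode}
b\xi'-b'\xi+\lambda\xi=(\lambda+1)\xi\sin^2\phi-V'P\qquad(|x|>1).
\end{equation}
Take a closed disc centered at $x_*$, disjoint from $[-1,1]\cup I$, in which $x_*$ is the only zero of $b$ for $M=M_*$. The functions $b$ and $P$ are holomorphic near this disc. Let $J=[x_-,x_+]$ be its real diameter.

\emph{Step 1: the problem outside $J$.} Consider the operator
\[
(\zeta,c_1,c_2,c_3)\mapsto\Big(\zeta-k\mathbf 1_{\R\setminus J}\big[(\lambda+1)\DD\xi-\xi+c_1+c_2x\big]-c_3\mathbf 1_J,\ P(x_*)\Big).
\]
By Lemma \ref{lem:fredholm} it is Fredholm of index zero, and it is continuous in $(M,\lambda)$ near $(M_*,0)$. We claim that it is injective at $(M_*,0)$.

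An element of the kernel satisfies $P(x_*)=0$, vanishes on $[-1,1]$, and solves \eqref{ode} outside $J$. Let $N=\sup_I|\xi|$. With constants independent of $\eta$,
\[
\|H(B\xi)\|_{L^2}\le C\eta^2N,\qquad|H(B\xi)|\le C\eta^{3/2}N\ \text{ on }(-\infty,x_*].
\]
Divide \eqref{ode} by $b^2$, and note that $\xi/b\to0$ at $\pm\infty$. Integrating over $x<-1$ gives $\int_{-\infty}^{-1}|V'|b^{-2}P\,dx=0$. So the affine function $\tilde c_1+c_2x$ is $O(\eta^{3/2}N)$ at the barycenter of the weight $|V'|b^{-2}$ on $(-\infty,-1)$. It is also $O(\eta^{3/2}N)$ at $x_*$. Thus $|\tilde c_1|+|c_2|\le C\eta^{3/2}N$.

For $x\in I$, integration from $+\infty$ gives
\[
|\xi(x)|\le|b(x)|\int_x^\infty\frac{|\xi|\sin^2\phi+|V'P|}{b^2}\,dy\le C\eta^2\big(\eta^{3/2}\eta^{-3}+\eta^2\eta^{-7/2}\big)N\le C\eta^{1/2}N .
\]
We fix $\eta$ small enough to force $N=0$. Then $P=0$, so $\xi=0$ outside $J$ and $c_3=0$. This proves the claim.

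For $(M,\lambda)$ near $(M_*,0)$ there is therefore exactly one solution outside $J$ with $P(x_*)=1$. It is holomorphic in $\lambda$ and uniformly bounded. From now on $\xi$ and $P$ denote this solution.

\emph{Step 2: matching across $J$.} Let $M<M_*$ and $S(x)=\int_{x_-}^xdy/b$. The function $P$ does not depend on the values of $\xi$ in $J$. Integrating \eqref{ode} across $J$, we see that $\FF(\lambda)$ has a nontrivial kernel exactly when
\[
\Delta(\lambda):=\int_J\frac{e^{\lambda S}V'P}{b^2}\,dx+\Big[\frac{e^{\lambda S}\xi}b\Big]_{x_-}^{x_+}=0 .
\]
In the disc we have
\[
b(x)=-\beta(x)\big((x-\bar x)^2+\epsilon^2\big),
\]
where $\beta$ is holomorphic and nonzero, and positive on $J$. As $M\uparrow M_*$ we have $\bar x\to x_*$ and $\epsilon\downarrow0$. By \eqref{ghost}, $\beta(\bar x)\to\beta_0>0$ and $\beta'(\bar x)\to\beta_1>0$.

Substitute $x=\bar x-\epsilon\cot s$. Then $\epsilon\beta_0S\to-s$ and $V'P\to1$ boundedly. Hence, locally uniformly in $\nu\in\C$,
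\begin{equation}\label{limit}
\beta_0^2\epsilon^3\Delta(\epsilon\beta_0\nu)\longrightarrow\int_0^\pi e^{-\nu s}\sin^2s\,ds=\frac{2(1-e^{-\pi\nu})}{\nu(\nu^2+4)} .
\end{equation}
The limit has a simple zero at $\nu=-4i$.

To locate the corresponding zero of $\Delta$, let $z=\bar x+i\epsilon$ and
\[
\lambda_\epsilon=2b'(z)=-4i\epsilon\beta(z).
\]
The logarithmic derivative of $e^{\lambda_\epsilon S}b^{-2}$ is $(\lambda_\epsilon-2b')/b$, which has no pole at $z$. So the integrand in $\Delta(\lambda_\epsilon)$ is holomorphic in the upper half of the disc. We move the contour to the upper semicircle, where the integrand is uniformly bounded. This gives $\Delta(\lambda_\epsilon)=O(1)$.

Since $\lambda_\epsilon/(\epsilon\beta_0)\to-4i$, it follows from \eqref{limit} that $\Delta$ has a simple zero $\lambda_0=\lambda_\epsilon+O(\epsilon^4)$. Its real part is $4\beta_1\epsilon^2+o(\epsilon^2)$, which is positive.
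\end{proof}

\subsection{Proof of Proposition \ref{prop:unstable}}
Fix $\eta$ and $M$ as in Lemma \ref{lem:singular}, and a small circle around $\lambda_0$ in $\Re\lambda>0$. Then $\FF$ is invertible on the circle, but not everywhere inside it. This property survives perturbations that are small in the sense of \eqref{topology}. Otherwise the maximum principle would bound the perturbed inverses uniformly inside the circle, and $\FF$ itself would be invertible there. We make two such perturbations.

\emph{Step 1: smoothing.} Let $\Omega_\delta(z)=\Omega(z+i\delta)$, and write $1/\Omega_\delta=V_\delta'-im_\delta$ on $\R$. Then $m_\delta>0$ is smooth and $V_\delta'=Hm_\delta$. For $z=x+i\delta$ with $x\le3/2$,
\[
\partial_x\arg\Omega(z)=-\tfrac\delta2\big(|z-1|^{-2}+|z+1|^{-2}\big)+O(\delta\eta^{5/2}\jb x^{-3})<0 .
\]
For $x\ge3/2$ and small $\delta$ we have $\arg\Omega(z)<\pi/2$. So $V_\delta'$ has exactly one zero $x_\delta$, and it is simple. On $|x|\le\frac12$ we have $\arg\Omega(z)=\frac\pi2+\delta\,\partial_x\log|\Omega(x)|+O(\delta^2)$. Hence $x_\delta\to x_0$.

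Normalize $V_\delta(x_\delta)=x_\delta$. As $\delta\to0$, we have $V_\delta'\to V'$ in $L^1\cap L^{3/2}$ and in $C^2[-\frac12,\frac12]$, and $xV_\delta'\to xV'$ uniformly on $|x|\ge10$. Therefore $k_\delta=V_\delta'/(x-V_\delta)$ is smooth and positive. Also $B_\delta$ is $a\delta$ plus the Poisson integral of $B$, so $B_\delta\to B$ uniformly. Thus all the quantities in \eqref{topology} converge. We fix a small $\delta$.

\emph{Step 2: the tails.} At infinity $m_\delta=M\delta x^{-2}+O(|x|^{-3})$. So $\delta k_\delta-m_\delta$ and its derivative are $O(|x|^{-3}\log|x|)$. We now correct $m_\delta$ so that $m=\delta k$ for large $|x|$.

Let $\chi_R(x)=\chi_1(x/R)$, where $0\le\chi_1\le1$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. Let $Y$ be the space of real functions $n$ supported in $|x|\ge R$, with norm $\|\jb xn\|_{H^1}$. For $\|n\|_Y\le1$ and large $R$, the function $V_\delta'+Hn$ has a unique zero near $x_\delta$. Let $V[n]$ be its primitive that equals $x$ at this zero, and let $k[n]=V[n]'/(x-V[n])$. Then
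\[
\|Hn\|_{H^1}\le CR^{-1}\|n\|_Y,\qquad|V[n]-V[\tilde n]|\le CR^{-1}\jb x^{1/2}\|n-\tilde n\|_Y .
\]
Hence $n\mapsto\chi_R(\delta k[n]-m_\delta)$ is a contraction of the unit ball of $Y$. Its fixed point satisfies $\|n\|_Y\to0$ as $R\to\infty$. Put $m=m_\delta+n$, $V=V[n]$ and $k=k[n]$.

The identity $xHn=H(xn)+\frac1\pi\int n$ shows that $\jb xHn\to0$ uniformly as $R\to\infty$. It also shows that $xV'\to\frac1\pi\int m$ at infinity. The fixed point equation then gives $x^2n\to0$ uniformly. On compact sets $Hn\to0$ with all derivatives. It follows that $k>0$ and $m=(1-\chi_R)m_\delta+\chi_R\delta k>0$. It also follows that the quantities in \eqref{topology} converge, since $B=m/(V'^2+m^2)$. We fix a large $R$.

In the fixed point equation, $Hn$ has a coefficient of size $O(1/R)$, and $V$ has one more derivative than $n$. Taking difference quotients gives $n\in H^j$, and then $\jb xn\in H^j$, for every $j$. The identity for $xHn$ now gives the bounds on $V'$ in (1). The bounds on $m$ follow because $m=\delta k$ for $|x|\ge2R$.

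Let $Q=\int_0^xm$ and $g(Q)=m/k$, and extend $g$ by $\delta$. Then \eqref{profile}, (1) and (2) hold. Lemmas \ref{lem:fredholm} and \ref{lem:eigen} give (3).\qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:local}}
Let $\TE_n$ be mollifications of $\TE$ in the variable $\log r$. They satisfy \eqref{H}, and \eqref{P} if $\TE$ does, with uniform constants. Let $X_0^n$ be the smooth curves of Lemma \ref{lem:approx}, and let $X^n$ be the corresponding solutions from Theorem \ref{thm:CS}. They are smooth for $t>0$ and continuous in $C^1$ at $t=0$. Shifting time by amounts that tend to zero, we may assume that they are smooth up to $t=0$. They then satisfy the hypotheses of Proposition \ref{prop:main} uniformly in $n$, with $b=4\|X_0'\|_{L^\infty}$ and $\rho=|X_0|_*/4$.

By Proposition \ref{prop:main} with $\gamma=3/4$ and Theorem \ref{thm:CS}, each $X^n$ extends to $[0,T_*]$, with uniform $C^{2,\gamma}$ bounds away from $t=0$. A subsequence converges to a classical solution $X$. It obeys the bounds of Proposition \ref{prop:main}, with $X(0)=X_0$. Its higher regularity follows from Theorem \ref{thm:CS}, applied at positive times.

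It remains to prove the convergence of $X'$ in $L^2$. The elastic energy $\mathcal E(X)=\int_\T\int_0^{|X'|}\TE(s)\,ds\,d\theta$ of a smooth solution decreases at the rate $\int|\nabla u|^2dx$. Since $|(X_0^n)'|\to|X_0'|$ in $L^1$, we get $\mathcal E(X(t))\le\mathcal E(X_0)$. Also $X'(t)\rightharpoonup X_0'$ as $t\to0$, and the energy density is a strictly convex function of $X'$. Hence the convergence is strong.\qed

\subsection{Proof of Theorem \ref{thm:global}}
By Lemma \ref{lem:approx}, the approximate solutions start with $\Phi_*:=\|\Phi\|_{L^\infty}\le\omega$ for a fixed $\omega<\pi/4$. We estimate them uniformly in $n$. The arguments for $\Phi_*$ and $K$ follow \cite{TW}.

Suppose $\Phi_*<\pi/4$. By \eqref{eq:r}, $\max r$ does not increase, so the diameter is bounded. The enclosed area $\pi R^2$ is conserved. So the length is at least $2\pi R$, which gives $\mu(\T)\ge c$. The diameter is at least $2R$, which gives $G(\Phi_*,R)$.

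By \eqref{Z}, $|\gamma_j|\le\Phi_*$ for every triple. At a pair with $\Phi_{12}=\Phi_*$ we therefore have $\gamma_1,\gamma_2\ge0$ and $\gamma_1+\gamma_2=\Phi_*$. Then \eqref{eq:Phi} gives $\dot\Phi_*\le-c\Phi_*$. So $\Phi_*$ stays below $\omega$ and decays exponentially.

Now let $t\ge T_*$. By \eqref{eq:kappa} and Lemma \ref{lem:geom}, $K\le\max\{K(T_*),2/D_1\}$. By \eqref{eq:r} and \eqref{W},
\[
\partial_t\log\max r\le-c\int_\T(\max r-r)\,d\theta,\qquad
\partial_t\log\min r\ge c\int_\T(r-\min r)\,d\theta-C\Phi_* .
\]
Thus $\min r\ge c$, and the oscillation of $r$ decays exponentially. Lemma \ref{lem:geom} gives $|X|_*\ge c$. Lemma \ref{lem:holder} and Theorem \ref{thm:CS} then give global existence with uniform $C^{2,1/2}$ bounds. All these estimates pass to the limit.

The $C^{2,1/2}$ bound implies $|\Phi|\le C\dd^{3/2}$. The arclength derivative of $\tilde\kappa(\theta,\cdot)$ is $2\dd^{-2}\sin\Phi$, so $\tilde\kappa(\theta,\eta)=\kappa(\theta)+O(\Phi_*^{1/3})$. Also $|\tilde\kappa(\theta,\eta)-\tilde\kappa(\eta,\theta)|\le2\Phi_*/\dd$. Comparing two points with a third that is far from both, we see that the oscillation of $\kappa$ decays exponentially.

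Thus $X(t)$ is exponentially close in $C^2$ to the set of uniformly parametrized circles. These are stationary, and the right side of \eqref{peskin} is locally Lipschitz from $C^2$ to $C^0$. So $\partial_tX$ decays exponentially, and the convergence follows.

If $X_0'\in\dot B^{1/2}_{2,1}$, we use mollifications of $X_0$ in place of Lemma \ref{lem:approx}. They converge in $C^1$, and the estimates of \cite{CS} hold for them uniformly. The limit is then the solution of Theorem \ref{thm:CS}.\qed

\subsection{Proof of Theorem \ref{thm:nonunique}}\label{sec:nonunique}
Let $Q,V,g$ be given by Proposition \ref{prop:unstable}. Let $q_0:\T\to[q_-,q_+]$ equal $q_\pm$ for $0<\pm x\le2$, and let it be smooth away from $0$. We first construct a continuum of solutions of \eqref{scalar} on $\T$ with data $q_0$. The passage from $\R$ to $\T$ is in the spirit of \cite{ABC2}, combined with a topological shooting argument.

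\emph{Step 1: the linear flow.} We use the pointwise identity
\[
2w\Lambda w=\Lambda(w^2)+\frac1\pi\int_\R\frac{(w(x)-w(x'))^2}{(x-x')^2}\,dx' .
\]
For a weight $G\ge c>0$ it gives
\begin{equation}\label{coercive}
\int Gw\Lambda w\ge c\|\Lambda^{1/2}w\|_{L^2}^2+\frac12\int w^2\Lambda G .
\end{equation}
Since $b'=V'-1$, we obtain in $L^2(\R)$
\[
\Re\langle\LL w,w\rangle\le-\tfrac12\|w\|^2-c\|\Lambda^{1/2}w\|^2+C\|\jb x^{-1}w\|\,\|w\| .
\]
Multiplication by $\jb x^{-1}$ is compact from $H^{1/2}$ to $L^2$. Hence $\LL+\frac14-\mathcal K$ is dissipative for some operator $\mathcal K$ of finite rank. The coefficients of $\LL$ are Lipschitz, so Friedrichs' lemma shows that $C_c^\infty$ is a core for the maximal realizations of $\LL$ and of its adjoint. By the Lumer--Phillips theorem, $\LL$ generates a semigroup, and its essential growth bound is at most $-\frac14$. In particular the spectrum in $\Re\lambda\ge0$ consists of finitely many eigenvalues of finite multiplicity \cite[Proposition IV.2.12, Theorem V.3.1]{EN}.

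Choose $\varkappa\in(0,\frac14)$ below the real part of an unstable eigenvalue, with no spectrum on $\Re\lambda=\varkappa$. Let $\Pi$ be the spectral projection for $\Re\lambda>\varkappa$. Its real range $E_u$ has finite positive dimension. There are $\eta>0$ and a Euclidean norm $|\cdot|$ on $E_u$ such that
\begin{equation}\label{dichotomy}
(\LL p,p)\ge(\varkappa+\eta)|p|^2\ \text{ on }E_u,\qquad\|e^{\tau\LL}(1-\Pi)\|\le Ce^{(\varkappa-\eta)\tau}\ \text{ for }\tau\ge0 .
\end{equation}
By density there is a linear map $\iota:E_u\to C_c^\infty(\R)$ with $\Pi\iota=1$.

\emph{Step 2: an approximate solution.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. For $|x|\le\pi$ and small $t$, put $y=x/t$, $\tau=\log t$, and
\[
\bar q=\chi(x)Q(y)+(1-\chi(x))q_0(x).
\]
The $j$-th derivative of $(1-\chi)t^{-1}m(x/t)$ is $O(t^{1-j}\jb x^{-2})$. The kernels of $H$ on $\T$ and on $\R$ differ by a smooth function on $(-2\pi,2\pi)$. Therefore
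\[
\Lambda\bar q=t^{-1}V'(y)+O(1),
\]
and the error remains bounded under powers of $t\partial_x$. Define $s(t)$ by $s(0)=0$ and $\dot s=H\bar q(t,0)-V(0)=O(|\log t|)$. Then $H\bar q-\dot s=V(y)+O(|x|)$. By \eqref{profile}, the residual
\[
f=\partial_t\bar q+(H\bar q-\dot s)\partial_x\bar q+g(\bar q)\Lambda\bar q
\]
satisfies $|(t\partial_x)^jf|\le C_j|\log t|$.

We work in the frame moving with $s(t)$, and write the unknown there as $q=\bar q+w$. Equation \eqref{scalar} becomes
\begin{equation}\label{weq}
\partial_tw+(Hq-\dot s)\partial_xw+g(q)\Lambda w+(\partial_x\bar q)Hw+(g(q)-g(\bar q))\Lambda\bar q=-f .
\end{equation}

\emph{Step 3: energy estimates.} Let $\|w\|_j=t^{j-1/2}\|\Lambda^jw\|_{L^2(\T)}$. These are the Sobolev seminorms in the variable $y$. Put $N^2=\|w\|_0^2+c_0\|w\|_2^2$, where $c_0>0$ is a small constant. Then $w$, $Hw$, $t\partial_xw$ and $t\Lambda w$ are $O(N)$ in $L^\infty$. We also have
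\[
t\big(|\partial_x\bar q|+|\Lambda\bar q|+|\Lambda(g(\bar q))|\big)\le C\jb y^{-1},\qquad\|tf\|_0+\|tf\|_2\le Ct^{1/3}.
\]
Suppose that $N$ is small. Testing \eqref{weq} with $w$ and using \eqref{coercive}, we get
\[
\partial_\tau\|w\|_0^2\le-\|w\|_0^2+C\big(N\|w\|_0+\|\jb y^{-1}w\|_0+t^{1/3}\big)\|w\|_0 .
\]
Next apply $\partial_y^2$ and test with $\partial_y^2w$. The two terms of top order are handled by integration by parts and by \eqref{coercive}. Every other term contains at most one second derivative of $w$, multiplied by bounded factors. After interpolation this gives
\begin{align*}
\partial_\tau\|w\|_2^2&\le-c\|w\|_{5/2}^2+C\big(\|w\|_0^2+\|w\|_2^2+t^{2/3}\big)\\
&\le-\|w\|_2^2+C\big(\|w\|_0^2+t^{2/3}\big).
\end{align*}
The same estimates, at higher order and for differences, give the usual local theory. Smooth data at a positive time have a smooth solution, which depends continuously on the data and persists while its $H^2$ norm is bounded.

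For small $\varepsilon>0$ let $W(\tau,y)=\chi(x/\varepsilon)w(t,x)$, regarded as a function of $y\in\R$. Then $\|\jb y^{-1}w\|_0\le\|W\|_{L^2}+(t/\varepsilon)\|w\|_0$. So if $N$ is small and $t\le t_0(\varepsilon)$,
\begin{equation}\label{N}
\partial_\tau N^2\le-\tfrac12N^2+C\|W\|_{L^2}^2+Ct^{2/3}.
\end{equation}
Multiplying \eqref{weq} by $t\chi(x/\varepsilon)$ gives
\begin{equation}\label{Weq}
\partial_\tau W=\LL W+F,\qquad\|F\|_{L^2(\R)}\le C\varepsilon N+CN^2+C_\varepsilon t^{1/3}.
\end{equation}
The term $C\varepsilon N$ comes from the error $O(|x|)$ in the drift, and $CN^2$ bounds the quadratic terms. The remaining errors come from $tf$, from $t\Lambda\bar q-V'$, and from commuting the cutoff and passing from $\T$ to $\R$. These last errors are $O_\varepsilon(t|\log t|N)$ for the drift, $O_\varepsilon(tN)$ for $\Lambda$, and $O_\varepsilon(t^{1/2}N)$ for $mH$. In \eqref{N} and \eqref{Weq}, $C$ does not depend on $\varepsilon$.

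\emph{Step 4: shooting.} Let $t_1\ll t_0$, and let $p_1\in E_u$ with $|p_1|\le1$. Solve \eqref{weq} with $w(t_1,x)=t_1^\varkappa(\iota p_1)(x/t_1)$. Put $p(t)=t^{-\varkappa}\Pi W$, so that $p(t_1)=p_1$.

Suppose that $|p|\le1$ and $N\le C_1t^\varkappa$ up to some time $t\le t_0$. For small $t_0$ we then have $\|F\|_{L^2}\le C\varepsilon C_1t^\varkappa$. Duhamel's formula for $(1-\Pi)W$, together with \eqref{dichotomy} and \eqref{N}, gives
\[
N\le C_2(1+\varepsilon C_1)t^\varkappa ,
\]
where $C_2$ is independent of $C_1$, $\varepsilon$ and $t_1$. We choose $C_1=4C_2$, then $\varepsilon$ small, and then $t_0$ small. It follows that $N\le C_1t^\varkappa$ as long as $|p|\le1$ and $t\le t_0$. Moreover
\[
\tfrac12\partial_\tau|p|^2\ge\eta-C\varepsilon C_1>0\qquad\text{when }|p|=1 .
\]

Stop the solution when $|p|=1$ or $t=t_0$, whichever comes first. The exit is transversal, so the final value of $p$ depends continuously on $p_1$. This defines a continuous map of the closed unit ball of $E_u$ into itself that fixes the boundary. Such a map is onto. Thus for every $|p_*|<1$ there is a solution on $[t_1,t_0]$ with $N\le C_1t^\varkappa$ and $p(t_0)=p_*$.

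Letting $t_1\to0$ along a subsequence, we obtain a solution on $(0,t_0]$ with the same two properties. Different values of $p_*$ give different solutions. Return to the fixed frame. Each solution takes values in $[q_--1,q_++1]$ and satisfies $|\partial_xq|\le C/t$ and $|Hq|\le C|\log t|$. As $t\to0$ it converges to $q_0$ locally uniformly away from $x=0$.

\emph{Step 5: return to the string.} For $q\in[q_--1,q_++1]$ define
\[
r(q)=r_*\exp\Big(-\int_0^q\frac{dq'}{g(q')}\Big),\qquad\TE(r(q))=4(q_++2-q),
\]
where $r_*$ is chosen so that $\int_\T dx/r(q_0)=2\pi$. Then $\TE>0$ and $\TE'=4g/r>0$. We extend $\TE$ to a law as in the theorem.

Let $q$ be one of our solutions. By \eqref{scalar}, $\varrho=1/r(q)$ satisfies $\partial_t\varrho+\partial_x(\varrho Hq)=0$. So
\[
\theta(t,x)=\int_0^x\frac{dx'}{r(q_0(x'))}-\int_0^t(\varrho Hq)(t',x)\,dt'
\]
has $\partial_x\theta=\varrho$. Its inverse $x(t,\theta)$ satisfies $\partial_\theta x=r(q)$ and $\partial_tx=Hq$. Let $\sigma=\TE(r(q))$, and put
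\[
X(t,\theta)=e^{ix(t,\theta)}-\frac1{8\pi}\int_0^t\!\int_\T e^{ix'}\sigma(t',x')\,dx'\,dt' .
\]
On a unit circle, the right side of \eqref{peskin} equals
\[
\frac{ie^{ix}}{8\pi}\pv\int_\T\Big(\cot\frac{x'-x}2+ie^{i(x'-x)}\Big)\sigma(x')\,dx'=ie^{ix}Hq-\frac1{8\pi}\int_\T e^{ix'}\sigma\,dx' .
\]
For Hooke's law this reduction is in \cite{TW}. Hence $X$ solves \eqref{peskin}.

The initial curve $X_0=e^{ix(0,\theta)}$ depends only on $q_0$. The derivative $X'=ir(q)e^{ix}$ is bounded above and below, and it converges to $X_0'$ in $L^2$. It satisfies \eqref{rates}, and it determines $q$. So we have a continuum of distinct solutions with the same data. They are smooth for $t>0$ by Theorem \ref{thm:CS}, and they extend globally from $t_0$ by Theorem \ref{thm:global}.\qed

\appendix
\section{Approximation of the initial data}\label{sec:approx}

A bound on $\Phi$ is not a convex condition on $X'$, so we use level curves of the Riemann map in place of mollification.

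\begin{lemma}\label{lem:approx}
Let $X_0$ be bi-Lipschitz with $\omega(X_0)<\omega_0<\pi/4$. There are smooth curves $X_0^n$ and a constant $A$ such that $X_0^n\to X_0$ uniformly, $|(X_0^n)'|\to|X_0'|$ in $L^1$, and
\[
\|(X_0^n)'\|_{L^\infty}\le2\|X_0'\|_{L^\infty},\qquad|X_0^n|_*\ge\tfrac12|X_0|_*,\qquad|\Phi^n|\le\omega_0+A\psi .
\]
If $\|\Phi_0\|_{L^\infty}<\pi/4$, then also $\|\Phi^n\|_{L^\infty}\le\|\Phi_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
The proof of \eqref{chord} applies to $X_0$ for almost every $\theta$. So short chords make an angle at most $\omega_0$ with the tangents at their endpoints. It follows that on every sufficiently short interval, almost all tangents lie in one sector of opening $2\omega_0<\pi/2$. By convexity so do all chords. We call this the sector property.

We may assume that $X_0$ is positively oriented. Let $f$ map the unit disc conformally onto the interior of the curve. Since the curve is rectifiable, $f$ extends to a homeomorphism of the closures, $f'$ lies in the Hardy space $H^1$, and the boundary map preserves null sets in both directions \cite[Theorems 2.6 and 6.8]{Pom}. For $0<h\le\pi$ let
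\[
a_h(z)=\arg\frac{f(ze^{ih})-f(z)}{ze^{ih}-z},\qquad a_h(0)=\arg f'(0).
\]
This function is harmonic in $z$, and it is jointly continuous in $h$ and $|z|\le1$. By the sector property, its boundary values are uniformly bounded and converge almost everywhere as $h\to0$. Hence $a_0=\arg f'$ is the Poisson integral of their limit. The functions
\[
\Psi_h(z)=a_0(z)+a_0(ze^{ih})-2a_h(z)
\]
are therefore harmonic and uniformly bounded.

For $\varrho<1$, $\Psi_h(\varrho e^{is})$ is the angle $\Phi(s,s+h)$ of the smooth curve $s\mapsto f(\varrho e^{is})$. The boundary values of $\Psi_h$ agree modulo $2\pi$ with the corresponding values of $\Phi_0$. For small $h$ the sector property gives $|\Psi_h|<\pi$ on the boundary, so they agree exactly. The maximum principle gives $|\Psi_h|\le\omega_0$ in the disc for almost all small $h$, and hence for all small $h$ by continuity.

Suppose that $\|\Phi_0\|_{L^\infty}<\pi/4$. Moving one of the two boundary points slightly changes $\Psi$ by less than $\pi$. So the multiple of $2\pi$ by which $\Psi$ differs from $\Phi_0$ is locally constant, and hence zero. Then $|\Psi_h|\le\|\Phi_0\|_{L^\infty}$ for all $h$.

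Let $\varrho_n\uparrow1$. Since $f'(\varrho_ne^{is})\to f'(e^{is})$ in $L^1$, the lengths of the level curves converge, and their constant speed parametrizations converge uniformly. Parametrize the $n$-th curve with speed proportional to a mollification of $|X_0'|$, starting at a point that tends to $X_0(0)$. This defines $X_0^n$, and it gives the stated convergence and the upper bound.

The parameter $s$, as a function of $\theta$, converges uniformly and is therefore equicontinuous. So there is $\delta>0$ such that $|\Phi^n|\le\omega_0$ for $|\theta-\eta|\le\delta$. Since $\Phi^n$ is uniformly bounded, this gives $A$.

Finally, the Poisson representation of $\arg f'$ shows that, for small $\delta$ and large $n$, the tangents of $X_0^n$ on any interval of length $\delta$ lie in a sector of opening $\pi/2$. On such intervals a chord is at least $1/\sqrt2$ times the arclength. Pairs that are farther apart are handled by uniform convergence. Hence $|X_0^n|_*\ge\frac12|X_0|_*$ for large $n$.
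\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{ABC2} D. Albritton, E. Bru\'e and M. Colombo, \emph{Gluing non-unique Navier--Stokes solutions}, Ann. PDE \textbf{9} (2023).

\bibitem{CCV} L. Caffarelli, C. H. Chan and A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. \textbf{24} (2011), 849--869.

\bibitem{CS} S. Cameron and R. M. Strain, \emph{Critical local well-posedness for the fully nonlinear Peskin problem}, Comm. Pure Appl. Math. \textbf{77} (2024); arXiv:2112.00692.

\bibitem{CHN1} K. Chen, R. Hu and Q.-H. Nguyen, \emph{Well-posedness for local and nonlocal quasilinear evolution equations in fluids and geometry}, arXiv:2407.05313.

\bibitem{CHN2} K. Chen, R. Hu and Q.-H. Nguyen, \emph{Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics}, arXiv:2604.10682.

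\bibitem{CN} K. Chen and Q.-H. Nguyen, \emph{The Peskin problem with $\dot B^1_{\infty,\infty}$ initial data}, arXiv:2107.13854.

\bibitem{CCF} A. C\'ordoba, D. C\'ordoba and M. A. Fontelos, \emph{Formation of singularities for a transport equation with nonlocal velocity}, Ann. of Math. \textbf{162} (2005), 1377--1389.

\bibitem{Dav} G. David, \emph{Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe}, Ann. Sci. \'Ecole Norm. Sup. \textbf{17} (1984), 157--189.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{FK} M. Felsinger and M. Kassmann, \emph{Local regularity for parabolic nonlocal operators}, Comm. Partial Differential Equations \textbf{38} (2013), 1539--1573; arXiv:1203.2126.

\bibitem{GH} E. Garc\'ia-Ju\'arez and S. V. Haziot, \emph{Critical well-posedness for the 2D Peskin problem with general tension}, arXiv:2311.10157.

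\bibitem{GMS} E. Garc\'ia-Ju\'arez, Y. Mori and R. M. Strain, \emph{The Peskin problem with viscosity contrast}, Anal. PDE \textbf{16} (2023); arXiv:2009.03360.

\bibitem{GHLL} I. Glogi\'c, M. Hofmanov\'a, T. Lange and E. Luongo, \emph{Non-uniqueness of mild solutions to supercritical heat equations}, arXiv:2501.17032.

\bibitem{JS} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015), 3734--3766.

\bibitem{LT} F.-H. Lin and J. Tong, \emph{Solvability of the Stokes immersed boundary problem in two dimensions}, Comm. Pure Appl. Math. \textbf{72} (2019), 159--226.

\bibitem{MRS} Y. Mori, A. Rodenberg and D. Spirn, \emph{Well-posedness and global behavior of the Peskin problem of an immersed elastic filament in Stokes flow}, Comm. Pure Appl. Math. \textbf{72} (2019), 887--980.

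\bibitem{Pes} C. S. Peskin, \emph{The immersed boundary method}, Acta Numer. \textbf{11} (2002), 479--517.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Rod} A. Rodenberg, \emph{2D Peskin problems of an immersed elastic filament in Stokes flow}, Ph.D. thesis, University of Minnesota, 2018.

\bibitem{Tong} J. Tong, \emph{Global solutions to the tangential Peskin problem in 2-D}, arXiv:2205.14723.

\bibitem{TW} J. Tong and D. Wei, \emph{Geometric properties of the 2-D Peskin problem}, arXiv:2304.09556.

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\end{thebibliography}
\end{document}
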